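\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\begin{document}
\title{Cohomology algebras which remember the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $Y$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$. If $Y$ lifts to characteristic $0$, then its $\ell$-adic cohomology algebras and its pro-$\ell$ fundamental groups, $\ell\neq p$, are those of a complex projective manifold. Serre \cite{serre} found varieties which do not lift. They are however quotients of liftable ones. For many purposes this is just as good, since a surjective morphism of smooth projective varieties induces an injection of cohomology algebras.

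Two stronger forms of non-liftability are now known.
\begin{enumerate}
\item Van Dobben de Bruyn \cite{vddb} constructed a surface over $\Fbar_p$ which is not dominated by any liftable smooth proper variety.
\item Hu and Zhang \cite{huzhang} constructed a simply connected variety over $\Fbar_p$ whose $\Q_\ell$-cohomology algebra has no $\Q$-form. Earlier, Esnault, Srinivas and Stix \cite{ess} had found an obstruction to lifting in the fundamental group.
\end{enumerate}
The proof of the first result starts from a lifting, and lifts along with it certain morphisms to curves and then a line bundle. It does not exclude that a dominating variety has the topology of a complex one. The obstructions of the second kind are topological, but they concern the variety itself. This leaves two questions open.
\begin{enumerate}
\item[(A)] Is the $\ell$-adic cohomology algebra of every smooth projective variety in characteristic $p$ a {\it subalgebra} of the cohomology algebra of a smooth complex variety?
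\item[(B)] Is every smooth projective variety in characteristic $p$ {\it dominated} by one which has, away from $p$, the \'etale homotopy type of a complex projective manifold, or at least of a finite complex?
\end{enumerate}
If one forgets the product, (A) is expected to have a positive answer in a very strong sense. Indeed, the Tate conjecture implies that every motive over $\Fbar_p$ embeds in one coming from a liftable variety. For this reason, a purely cohomological obstruction to domination by liftable varieties was considered unlikely in the introduction of \cite{vddb}.

We show in this paper that the cup-product provides such an obstruction, and that both questions have a negative answer. For (A), it does not help to allow complex varieties which are non-complete or of large dimension, nor to enlarge the coefficients, nor to replace characteristic $0$ by another positive characteristic.

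\begin{theo}\label{main}
For every prime $p$, there is a smooth projective surface $S$ over $\Fbar_p$ with the following property. Let $\ell\neq p$ be a prime, let $K$ be a field containing $\Q_\ell$, and let $X$ be either
\begin{enumerate}
\item\label{casecomplex} a compact K\"ahler manifold, or a smooth complex algebraic variety, not necessarily complete, or
\item\label{caseother} a smooth projective variety over an algebraically closed field of characteristic different from $p$ and $\ell$.
\end{enumerate}
Then every morphism of graded $K$-algebras $H^*(S,K)\rightarrow H^*(X,K)$ vanishes on $H^4(S,K)$. In particular, no such morphism is injective.
\end{theo}

Here cohomology with coefficients in $K$ is obtained by extension of scalars from $\ell$-adic or from rational singular cohomology, and Tate twists are ignored. As curves lift, the dimension of $S$ is the smallest possible. The same surface answers (B). We denote by $\Gamma^\ell$ the pro-$\ell$ completion of a discrete or profinite group $\Gamma$.

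\begin{theo}\label{dominating}
Let $Y$ be a smooth projective variety over an algebraically closed field $k\supset\Fbar_p$, admitting a dominant rational map to $S_k$.
\begin{enumerate}
\item\label{domone} Let $\ell\neq p$. Then $H^*(Y,K)$ does not embed as a graded algebra in any of the algebras $H^*(X,K)$ of Theorem \ref{main}, and $\pi_1(Y)^\ell$ is not the pro-$\ell$ completion of the fundamental group of a compact K\"ahler manifold.
\item\label{domtwo} For any graded $\Q$-algebra $M$ (resp. any finitely generated group $\Gamma$), there is a set of primes $\ell$ of positive density for which $H^*(Y,\Q_\ell)\not\cong M\otimes\Q_\ell$ (resp. $\pi_1(Y)^\ell\not\cong\Gamma^\ell$).
\end{enumerate}
In particular, $Y$ does not have the prime-to-$p$ \'etale homotopy type of a finite complex.
\end{theo}

Such varieties $Y$ are not exceptional: every variety of dimension $\geq2$ over $k$ has an alteration of this kind (Remark \ref{cofinal}).

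The construction combines three known ideas. The first is Serre's observation that the endomorphism algebra of a supersingular elliptic curve cannot act on a real plane. The second is Voisin's method \cite{voisin} of recording an endomorphism in a cohomology algebra by a configuration of subspaces of $H^1$. The third, used in \cite{vddb}, is that maps to curves of genus $\geq2$ are inherited by dominating varieties. The difficulty specific to (A) is that a subalgebra of $H^*(X,\C)$ need not be defined over $\R$, nor be stable under the Hodge decomposition. We deal with it by projecting the subalgebra to the holomorphic forms on $X$, where its relations become differential equations.

Section \ref{secweb} describes the surface and the structure carried by its cohomology algebra. This structure is excluded for complex manifolds in section \ref{sechodge}, and in the other positive characteristics in section \ref{secpencils}. Theorem \ref{dominating} is proved in the last section. All the arguments use classes of degree $1$, so they say nothing about (A) and (B) for simply connected varieties.

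\section{Webs in cohomology algebras}\label{secweb}

We fix the prime $p$ and a supersingular elliptic curve $E$ over $\Fbar_p$. By Deuring \cite{deuring}, $D_p:={\rm End}(E)\otimes\Q$ is the quaternion algebra ramified exactly at $p$ and $\infty$. As it is definite, we can choose $\phi_E,\,\psi_E\in{\rm End}(E)$ and integers $m,\,n>0$ such that $\phi_E,\,\psi_E$ satisfy the relations
\begin{eqnarray}\label{quat}
\phi^2=-m,\qquad\psi^2=-n,\qquad\phi\psi=-\psi\phi.
\end{eqnarray}
These relations are a presentation of the $\Q$-algebra $D_p$.

\begin{Defi}\label{defweb}
Let $A$ be a graded commutative algebra over a field $K$ of characteristic $0$. A $p$-web in $A$ consists of a symplectic $K$-vector space $(V,\langle\,,\rangle)$ of finite dimension $\geq4$, a plane $W\subset V$, two endomorphisms $\phi,\,\psi$ of $W$ satisfying (\ref{quat}), and linear maps $\gamma_1,\ldots,\gamma_5:V\rightarrow A^1$, subject to the following conditions.
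\begin{enumerate}
\item[{\rm (W1)}] There are $\eta_i\in A^2$ such that $\gamma_i(v)\cup\gamma_i(v')=\langle v,v'\rangle\,\eta_i$ for all $v,\,v'\in V$.
\item[{\rm (W2)}] On $W$, we have
$$\gamma_3=\gamma_1+\gamma_2,\qquad\gamma_4=\gamma_1+\gamma_2\circ\phi,\qquad\gamma_5=\gamma_1+\gamma_2\circ\psi.$$
\item[{\rm (W3)}] For a basis $w_1,\,w_2$ of $W$, we have
$$\gamma_1(w_1)\cup\gamma_1(w_2)\cup\gamma_2(w_1)\cup\gamma_2(w_2)\neq0.$$
\end{enumerate}
\end{Defi}

\begin{rema}\label{nondeg}{\rm
By (W3), the space $T:=\gamma_1(W)+\gamma_2(W)$ has dimension $4$. Moreover $\bigwedge^2T\rightarrow A^2$ is injective, because every non-zero element of $\bigwedge^2T$ divides a generator of $\bigwedge^4T$. By (W2), each $\gamma_i(W)$ is a plane in $T$. Hence $\eta_i\neq0$, and (W1) shows that $\gamma_i$ is injective.}
\end{rema}

\begin{ex}\label{example}
Let $\pi:C\rightarrow E$ be a finite morphism, where $C$ is a smooth projective curve of genus $\geq2$, for instance a smooth ample curve in $E\times E$. Consider the closed subset of $C^5$ defined by
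\begin{eqnarray}\label{equations}
\pi(c_3)&=&\pi(c_1)+\pi(c_2),\nonumber\\
\pi(c_4)&=&\pi(c_1)+\phi_E(\pi(c_2)),\\
\pi(c_5)&=&\pi(c_1)+\psi_E(\pi(c_2)).\nonumber
\end{eqnarray}
Its projection to the first two factors is finite and surjective. Our surface $S$ is a projective desingularization of an irreducible component which dominates $C\times C$.
\end{ex}

Let $Y$ be a smooth projective variety with a dominant rational map to $S_k$. A rational map from $Y$ to a curve of positive genus is a morphism. We thus get morphisms $h_1,\ldots,h_5:Y\rightarrow C_k$ satisfying (\ref{equations}), with $(h_1,h_2)$ surjective.

\begin{lemm}\label{webexists}
The maps $\gamma_i=h_i^*$ define a $p$-web in $H^*(Y,\Q_\ell)$.
\end{lemm}
{\bf Proof.} Take $V=H^1(C,\Q_\ell)$ with its intersection form, and $W=H^1(E,\Q_\ell)$, embedded in $V$ by $\pi^*$, with $\phi=\phi_E^*$ and $\psi=\psi_E^*$. Then (W1) holds, $\eta_i$ being the pull-back of the class of a point. Pull-back on $H^1(E,\Q_\ell)$ is additive in the morphism to $E$, which gives (\ref{quat}) and (W2). Finally, the product in (W3) is the pull-back of a generator of $H^4(E\times E,\Q_\ell)$ by a surjective morphism of smooth projective varieties, so it is not zero.
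\cqfd

A morphism of graded algebras $H^*(S,K)\rightarrow A$ which is non-zero on $H^4(S,K)$ carries this web to a $p$-web in $A$. So does an injective morphism $H^*(Y,K)\rightarrow A$. Hence Theorem \ref{main} and the first assertion of Theorem \ref{dominating}.\ref{domone} will be proved once we know that the algebras $H^*(X,K)$ contain no $p$-web. This is the content of Theorems \ref{complex} and \ref{otherchar} below. (A variety in characteristic $0$ has the $\ell$-adic cohomology algebra of a complex one, so it is covered by the former.)

\section{Obstructions coming from Hodge theory}\label{sechodge}

This section is devoted to the following statement.

\begin{theo}\label{complex}
Let $X$ be a connected compact K\"ahler manifold or a smooth connected complex algebraic variety, and let $K$ be a field of characteristic $0$. Then $H^*(X,K)$ contains no $p$-web.
\end{theo}

\subsection{Two lemmas on differential forms}

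Here $X$ can be any connected complex manifold.

\begin{lemm}\label{rankone}
Let $V$ be a complex symplectic vector space of dimension $\geq4$, and let $\lambda$ be a linear map from $V$ to the complex $1$-forms on $X$. If $\lambda(v)\wedge\lambda(v')=\langle v,v'\rangle\,\Theta$ for a fixed $2$-form $\Theta$ and all $v,\,v'$, then $\Theta=0$.
\end{lemm}
{\bf Proof.} Evaluate both sides on two tangent vectors $\xi,\,\zeta$ at a point. On the left we get an alternating form on $V$ of rank $\leq2$. On the right we get a form of rank $\geq4$, unless $\Theta(\xi,\zeta)=0$.
\cqfd

The next lemma is a version of the classical fact that a $3$-web has at most one abelian relation \cite{blaschkebol}.

\begin{lemm}\label{threeweb}
Let $W$ be a complex plane, and let $\lambda,\,\mu$ be linear maps from $W$ to the closed holomorphic $1$-forms on $X$. Assume that $\lambda(W)\wedge\mu(W)\neq0$, and that $\nu(W)\wedge\nu(W)=0$ for $\nu=\lambda,\,\mu,\,\lambda+\mu$. Then $\lambda$ and $\mu$ have the same kernel, and this kernel is a line.
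\end{lemm}
{\bf Proof.} Choose a basis $w_1,\,w_2$ of $W$ such that $\alpha:=\lambda(w_1)$ and $\beta:=\mu(w_1)$ are both non-zero. Then $\lambda(w_2)=f\alpha$ and $\mu(w_2)=g\beta$ for some meromorphic functions $f,\,g$. The first assumption therefore gives $\alpha\wedge\beta\neq0$. From
$$0=(\alpha+\beta)\wedge(f\alpha+g\beta)=(g-f)\,\alpha\wedge\beta$$
we get $f=g$. As $\alpha,\,\beta,\,f\alpha,\,f\beta$ are closed, we have $df\wedge\alpha=df\wedge\beta=0$. Since $\alpha$ and $\beta$ are independent at a general point, $f$ is a constant. Both kernels are then generated by $w_2-fw_1$.
\cqfd

\subsection{Holomorphic part of a web}

We need the following facts from Hodge theory. There is a bigrading
$$H^j(X,\C)=\bigoplus_{0\leq r,s\leq j}I^{r,s}$$
compatible with the cup-product. It is the Hodge decomposition in the compact K\"ahler case, and Deligne's splitting of the mixed Hodge structure in the algebraic case (see \cite{hodge2}, and \cite{ps}, Chapters 3 and 4). The part with $r=j$ is $F^jH^j(X,\C)$. It is the space of holomorphic $j$-forms on $X$, with logarithmic poles at infinity in the algebraic case; these forms are closed and inject into cohomology. In degree $1$ we have $H^1=F^1H^1\oplus I^{0,1}$ and $\overline{I^{0,1}}\subset F^1H^1$.

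Thus every class $x\in H^1(X,\C)$ decomposes as $x=x'+x''$, where we view $x'\in F^1H^1$ as a closed holomorphic form, and $x''\in I^{0,1}$ as a closed antiholomorphic form. We claim that
\begin{eqnarray}\label{pointwise}
\sum_j x_j\cup y_j=0\quad\Longrightarrow\quad\sum_j x_j'\wedge y_j'=0,\quad\sum_j x_j''\wedge y_j''=0,
\end{eqnarray}
where the equalities on the right are equalities of forms. Indeed, taking the components with $r=2$ and $r=0$ shows that they hold in cohomology. The first form, and the conjugate of the second one, are (logarithmic) holomorphic $2$-forms, so they vanish.

\medskip

\noindent{\bf Proof of Theorem \ref{complex}.} Suppose there is a $p$-web in $H^*(X,K)$. It is defined over a finitely generated subfield of $K$, which embeds in $\C$. We may thus assume that $K=\C$.

By (W1) and (\ref{pointwise}), the map $v\wedge v'\mapsto\gamma_i(v)'\wedge\gamma_i(v')'$ vanishes on the kernel of $\langle\,,\rangle:\bigwedge^2V\rightarrow\C$, and similarly for the antiholomorphic parts. Lemma \ref{rankone} gives
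\begin{eqnarray}\label{foliations}
\gamma_i(V)'\wedge\gamma_i(V)'=0,\qquad\gamma_i(V)''\wedge\gamma_i(V)''=0,\qquad i=1,\ldots,5.
\end{eqnarray}
Put $\lambda_i(w):=\gamma_i(w)'$ for $w\in W$. Let us check that
\begin{eqnarray}\label{transverse}
\lambda_1(W)\wedge\lambda_2(W)\neq0.
\end{eqnarray}
Write the product in (W3) as $x_1\cup x_2\cup x_3\cup x_4$, and expand it using $x_j=x'_j+x''_j$. By (\ref{foliations}) we have $x''_1\wedge x''_2=x''_3\wedge x''_4=0$, so the terms with at least three antiholomorphic factors vanish. All the other terms have at least two holomorphic factors. If (\ref{transverse}) were false, they would vanish as well by (\ref{foliations}), contradicting (W3).

By (W2), (\ref{foliations}) and (\ref{transverse}), and because $\phi$ and $\psi$ are invertible, Lemma \ref{threeweb} applies to the three pairs
$$(\lambda_1,\lambda_2),\qquad(\lambda_1,\lambda_2\circ\phi),\qquad(\lambda_1,\lambda_2\circ\psi).$$
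Hence $L:={\rm Ker}\,\lambda_1={\rm Ker}\,\lambda_2$ is a line, and $\phi^{-1}(L)=\psi^{-1}(L)=L$. Then $\phi$ and $\psi$ act on $L$ by non-zero scalars, which contradicts $\phi\psi=-\psi\phi$.
\cqfd

\begin{rema}{\rm
Lemma \ref{webexists} holds, with the same proof, for rational crystalline cohomology. So case \ref{casecomplex} of Theorem \ref{main} is also true for the crystalline cohomology algebra of $S$.}
\end{rema}

\section{Obstructions coming from pencils}\label{secpencils}

In positive characteristic, $\ell$-adic classes are not represented by forms, and we will use fibrations over curves instead. We shall prove:

\begin{theo}\label{otherchar}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p'>0$, let $\ell\neq p'$, and let $K\supset\Q_\ell$ be a field. If $H^*(X,K)$ contains a $p$-web, then $p'=p$.
\end{theo}

\subsection{Pencils on a surface}

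In this subsection, $X$ is a smooth projective surface over an algebraically closed field of characteristic $\neq\ell$, and the coefficients are $\Q_\ell$ or $\Qbar_\ell$. A {\it pencil} is a morphism $f:X\rightarrow B$ onto a smooth projective curve, with $f_*\mathcal{O}_X=\mathcal{O}_B$. We associate to it the subspace $U=f^*H^1(B)\cong H^1(B)$ of $H^1(X)$. The cup-product on $U$ is the intersection form of $B$, multiplied by the class $[F]\neq0$ of a fiber.

\begin{lemm}\label{separable}
Let $u_1,\ldots,u_r\in U$ be linearly independent, and let $v_1,\ldots,v_r\in H^1(X)$ satisfy $\sum_ju_j\cup v_j=0$. Then all the $v_j$ belong to $U$.
\end{lemm}
{\bf Proof.} Multiplying the relation by elements of $U$ dual to the $u_j$, we get $[F]\cup v_j=0$. So it suffices to show that a class $v$ with $[F]\cup v=0$ lies in $U$.

Write $F=\sum_sm_sF_s$, and let $\nu_s:\widetilde F_s\rightarrow X$ be the normalization of the component $F_s$. We have
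$$\sum_sm_s\langle\nu_s^*v,\nu_s^*v'\rangle=0\quad\hbox{for all }v'\in H^1(X).$$
The form $\sum_sm_s\langle\,,\rangle$ on $\bigoplus_sH^1(\widetilde F_s)$ is the Weil pairing of a polarization of $\prod_s{\rm Pic}^0(\widetilde F_s)$. The image of $H^1(X)$ is spanned by the Tate module of an abelian subvariety, namely the image of ${\rm Pic}^0(X)_{red}$. As a polarization restricts to a polarization, the form is non-degenerate on this image. Hence $\nu_s^*v=0$ for all $s$.

Let $Q$ be the quotient of ${\rm Alb}\,X$ by the images of the Jacobians of the $\widetilde F_s$, and let $q:X\rightarrow Q$ be the natural map. We have just seen that $v\in q^*H^1(Q)$. The pull-back by $q$ of an ample line bundle has degree $0$ on $F$, hence on every fiber of $f$. So $q$ contracts all the fibers and factors through $f$, which gives $v\in U$.
\cqfd

The following is the counterpart of Lemma \ref{threeweb}.

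\begin{lemm}\label{threepencils}
Let $f_i:X\rightarrow B_i$, $i=1,2,3$, be pencils with associated subspaces $U_i$, such that $(f_1,f_2):X\rightarrow B_1\times B_2$ is surjective. Assume that
$$N:=\{(u_1,u_2)\in U_1\times U_2,\ u_1+u_2\in U_3\}$$
has non-zero projections to both factors. Then there are an elliptic curve $Q$ and non-constant morphisms $q_1:B_1\rightarrow Q$, $q_2:B_2\rightarrow Q$, such that
$$N=\{(f_1^*q_1^*w,\,f_2^*q_2^*w),\ w\in H^1(Q)\}.$$
In particular, $N$ has dimension $2$.
\end{lemm}
{\bf Proof.} Let $J_i$ be the Jacobian of $B_i$, and let $Q$ be the cokernel of ${\rm Alb}\,X\rightarrow J_1\times J_2\times J_3$. Using a point of $X$ and its images as base points, we get morphisms $q_i:B_i\rightarrow Q$ with $\sum_iq_i\circ f_i=0$. Their images $Z_i$ contain $0$ and generate $Q$. As $H^1(Q)$ is the kernel of $\bigoplus_iH^1(B_i)\rightarrow H^1(X)$, the formula for $N$ holds. It remains to see that $\dim Q=1$.

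By the assumption on $N$, both $Z_1$ and $Z_2$ are curves. As $(f_1,f_2)$ is surjective, we have $Z_1+Z_2\subset-Z_3$. But $Z_3$ is irreducible of dimension $\leq1$, and $Z_1+Z_2$ contains $Z_1$ and $Z_2$. Hence
$$Z_1=Z_2=Z_1+Z_2=-Z_3.$$
For $z\in Z_1$ we then have $z+Z_1=Z_1$, so that $-z\in Z_1$. Thus the curve $Z_1$ is a subgroup of $Q$. As it generates $Q$, it is equal to $Q$.
\cqfd

\subsection{Isotropic planes}

To produce pencils, we need an $\ell$-adic form of the Castelnuovo--de Franchis lemma. We obtain it from generic vanishing, in the manner of \cite{gl}, \cite{beauville}. We use two known results, both over $\Fbar_{p'}$ and with $\ell\neq p'$.

\begin{enumerate}
\item[(a)] {\it Formality} (Deligne \cite{weil2}, 5.3; see also \cite{pridham}). Let $X$ be smooth and projective, and let $H_j$ be the dual of $H^j(X,\Q_\ell)$. The Lie algebra $\mathfrak g$ of the $\Q_\ell$-pro-unipotent completion of $\pi_1(X)$ is isomorphic to the completed free Lie algebra on $H_1$, modulo the closed ideal generated by the image of the dual $H_2\rightarrow\bigwedge^2H_1$ of the cup-product. The isomorphism can be chosen to induce the identity on $H_1$. (The weights of Frobenius grade $\mathfrak g$, and the relations are quadratic because $H^2$ is pure of weight $2$.)
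\item[(b)] {\it Generic vanishing} (Weissauer \cite{weissauer}, Vanishing Theorem, with the terminology of \cite{kw}). Let $P$ be a perverse $\Qbar_\ell$-sheaf on an abelian variety $A$, both defined over a finite field. For a continuous character $\chi:\pi_1(A)\rightarrow\Qbar_\ell^*$, let $L_\chi$ be the associated local system. There are finitely many non-zero abelian subvarieties $A_j\subset A$ and characters $\chi_j$ with the following property: if $H^i(A,P\otimes L_\chi)\neq0$ for some $i\neq0$, then $\chi$ agrees with $\chi_j$ on $\pi_1(A_j)$ for some $j$.
\end{enumerate}

\begin{lemm}\label{cdf}
Let $X$ be a smooth projective surface over $\Fbar_{p'}$, and let $a,\,b\in H^1(X,\Qbar_\ell)$ be linearly independent, with $a\cup b=0$. Then $a\in f^*H^1(B)$ for some pencil $f:X\rightarrow B$.
\end{lemm}
{\bf Proof.} We view $a$ and $b$ as continuous homomorphisms from $\Pi:=\pi_1(X)^\ell$ to a finite extension $\Lambda$ of $\Q_\ell$, with ring of integers $\mathcal O$. After scaling, $a$ takes its values in $\ell\mathcal O$, so that $\chi:=\exp(ta)$ is a character of $\Pi$ with values in $1+t\mathcal O[[t]]$. We first prove that
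\begin{eqnarray}\label{jump}
H^1(X,L_{\exp(t_0a)})\neq0\quad\hbox{for all }t_0\in\ell\mathcal O.
\end{eqnarray}

Let $\Lambda_e:=\Lambda[t]/(t^e)$, $e\geq1$. The matrices $\left(\begin{smallmatrix}x&y\\0&0\end{smallmatrix}\right)$ with $x\in t\Lambda_e$, $y\in\Lambda_e$ form a nilpotent Lie algebra. Send $v\in H_1$ to the matrix with $x=ta(v)$, $y=b(v)$. The bracket of the images of $v$ and $v'$ has $x=0$ and $y=t(a(v)b(v')-a(v')b(v))$. Since $a\cup b=0$, the relations in (a) are satisfied, and we get a morphism from $\mathfrak g$. Exponentiating it gives a continuous homomorphism
$$g\mapsto\begin{pmatrix}\chi(g)&c(g)\\0&1\end{pmatrix}$$
from $\Pi$ to $GL_2(\Lambda_e)$. Thus $c$ is a $1$-cocycle for $\chi$ with values in $\Lambda_e$, and $c\equiv b$ modulo $t$. Another such cocycle is $(\chi-1)/t$, which is congruent to $a$ modulo $t$.

Write $\Pi$ as a quotient of the free pro-$\ell$ group $\Phi$ on $g_1,\ldots,g_d$. Let $\partial_j:\Phi\rightarrow\mathcal O[[t]]$ be the continuous cocycle for $\chi$ such that $\partial_j(g_i)=\delta_{ij}$. Consider the matrix $\mathcal M=(\partial_j(\rho))$, which has $d$ columns and one row for each $\rho\in{\rm Ker}(\Phi\rightarrow\Pi)$. Evaluation at the $g_j$ identifies the cocycles of $\Pi$ with values in $\Lambda_e$ with the kernel of $\mathcal M$ modulo $t^e$. It identifies the $\Lambda$-valued cocycles for $\exp(t_0a)$ with the kernel of $\mathcal M(t_0)$.

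We found two elements in the kernel of $\mathcal M$ modulo $t^e$ which are independent modulo $t$. So the minors of size $d-1$ of $\mathcal M$ vanish modulo $t^e$. This holds for all $e$, hence they vanish identically. The space of cocycles for $\exp(t_0a)$ has therefore dimension $\geq2$. The coboundaries have dimension $\leq1$, and (\ref{jump}) follows by inflation.

Now choose a morphism $q:X\rightarrow A$ to an abelian variety of the smallest possible dimension such that $a=q^*a_0$ for some $a_0\in H^1(A,\Qbar_\ell)$. (The Albanese map shows that such morphisms exist.) Suppose that $q(X)$ is a surface. Then $q$ is semismall, so $P:=Rq_*\Qbar_\ell[2]$ is perverse, and it is defined over a finite field. By (\ref{jump}),
$$H^{-1}(A,P\otimes L_{\exp(t_0a_0)})\neq0$$
for all sufficiently small $t_0$. By (b), two of these characters, corresponding to distinct values of $t_0$, agree on $\pi_1(A_j)$ for some $j$. Then $a_0$ vanishes on $A_j$ and comes from $A/A_j$, contradicting the minimality of $A$. As $a\neq0$, it follows that $q(X)$ is a curve, and the Stein factorization of $q$ is the required pencil.
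\cqfd

\noindent{\bf Proof of Theorem \ref{otherchar}.} Once $\dim V$ is fixed, a $p$-web is a solution of a system of polynomial equations and inequations over $\Q_\ell$. So we may assume that $K=\Qbar_\ell$. By spreading out and smooth proper base change, we may assume that the ground field is $\Fbar_{p'}$. By (W3), $\dim X\geq2$. We replace $X$ by a smooth surface cut out by hyperplanes. By the weak Lefschetz theorem, restriction is bijective on $H^1$ and injective on $H^2$. Hence (W1), (W2) and the conclusions of Remark \ref{nondeg} still hold, and this is all we shall use.

Each $\gamma_i(V)$ contains two independent classes with zero product. By Lemma \ref{cdf}, there is a pencil $f_i:X\rightarrow B_i$ whose subspace $U_i$ contains $\gamma_i(v)$ for some $v\neq0$. By Lemma \ref{separable}, $U_i$ contains $\gamma_i(v^\perp)$. Applying this again to a vector $v'\in v^\perp$ independent of $v$, we get $\gamma_i(V)=\gamma_i(v^\perp+v'^\perp)\subset U_i$.

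The map $(f_1,f_2)$ is surjective. Indeed, otherwise the two pencils coincide, and the cup-product has rank $\leq1$ on $\bigwedge^2T$, contrary to Remark \ref{nondeg}. For $i=3,4,5$, put
\begin{eqnarray}\label{defN}
N_i:=\{(u_1,u_2)\in U_1\times U_2,\ u_1+u_2\in U_i\}.
\end{eqnarray}
By (W2), $N_i$ contains the graph of the isomorphism $\tau_i:\gamma_1(W)\rightarrow\gamma_2(W)$, where
\begin{eqnarray}\label{deftau}
\tau_3=\gamma_2\gamma_1^{-1},\qquad\tau_4=\gamma_2\phi\gamma_1^{-1},\qquad\tau_5=\gamma_2\psi\gamma_1^{-1}.
\end{eqnarray}
By Lemma \ref{threepencils}, $N_i$ is equal to this graph, and it is given by an elliptic curve $Q_i$ together with surjective homomorphisms $J_1\rightarrow Q_i$ and $J_2\rightarrow Q_i$ from the Jacobians of $B_1$ and $B_2$.

The three spaces $H^1(Q_i)$ have the same image $\gamma_1(W)$ in $H^1(J_1)=U_1$. So the three maps $J_1\rightarrow Q_i$ factor through one elliptic quotient $E_1$ of $J_1$, with $H^1(E_1)=\gamma_1(W)$. We get similarly an elliptic quotient $E_2$ of $J_2$. Then $\tau_i$ is induced by the quasi-isogeny $E_2\rightarrow Q_i\leftarrow E_1$. It follows that
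$$\tau_3^{-1}\tau_4=\gamma_1\phi\gamma_1^{-1},\qquad\tau_3^{-1}\tau_5=\gamma_1\psi\gamma_1^{-1}$$
are induced by elements of ${\rm End}(E_1)\otimes\Q$. This algebra acts faithfully on $H^1(E_1)$, so these elements satisfy (\ref{quat}) and generate a copy of $D_p$. Thus $E_1$ is supersingular and $D_{p'}\cong D_p$, that is, $p'=p$.
\cqfd

This completes the proof of Theorem \ref{main}.

\section{Topology of dominating varieties}

We finally turn to Theorem \ref{dominating}. In statement \ref{domtwo} there is no geometry on the side of $M$ or $\Gamma$, so we have to recover the pencils of $Y$ from the cup-product alone. We do this as in Deligne's lemma (\cite{voisin}, \cite{voisinhodge}), by exhibiting their subspaces as the spans of components of an intrinsically defined algebraic set. As in \cite{voisinhodge}, the components are recognized by computing a tangent space.

\subsection{Distinguished subspaces}

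A {\it pair} $(H,R)$ over a field $K$ of characteristic $0$ consists of a finite dimensional vector space $H$ and a subspace $R\subset\bigwedge^2H$. The pair of a graded commutative algebra $A$ is given by $H=A^1$ and $R={\rm Ker}(\bigwedge^2A^1\rightarrow A^2)$.

Let $G\subset{\rm Grass}(2,H)$ be the closed subscheme of planes $P$ such that $\bigwedge^2P\subset R$. If $K$ is algebraically closed, we say that a subspace of $H$ is {\it distinguished} if it is spanned by the planes of one connected component of $G$. There are finitely many distinguished subspaces. They are the same over any larger algebraically closed field.

\begin{lemm}\label{distinguished}
Let $f:X\rightarrow B$ be a pencil on a smooth projective surface, with $B$ of genus $\geq2$. Then $U=f^*H^1(B,\Qbar_\ell)$ is distinguished for the pair of $H^*(X,\Qbar_\ell)$.
\end{lemm}
{\bf Proof.} The scheme $G_U:=G\cap{\rm Grass}(2,U)$ is the Grassmannian of isotropic planes in a symplectic space of dimension $\geq4$. It is smooth and connected, and its planes span $U$. Let $P\in G_U$ have basis $a,\,b$. A tangent vector to $G$ at $P$ is given by two classes $\dot a,\,\dot b\in H$, modulo $P$, such that
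$$\dot a\cup b+a\cup\dot b=0.$$
By Lemma \ref{separable}, $\dot a$ and $\dot b$ lie in $U$. Thus $G$ and its smooth closed subscheme $G_U$ have the same tangent space at $P$, and they coincide near $P$. Hence $G_U$ is a connected component of $G$.
\cqfd

\begin{Defi}
Let $U_1,\ldots,U_5$ be subspaces of a vector space $H$, and define $N_3,\,N_4,\,N_5$ by (\ref{defN}). The quintuple $(U_i)$ is quaternionic if there are planes $W_1\subset U_1$ and $W_2\subset U_2$ such that each $N_i$ is the graph of an isomorphism $\tau_i:W_1\rightarrow W_2$, and if the endomorphisms $\tau_3^{-1}\tau_4$ and $\tau_3^{-1}\tau_5$ of $W_1$ satisfy (\ref{quat}).
\end{Defi}

\begin{lemm}\label{noreal}
Let $H$ be a real vector space. No quaternionic quintuple in $H\otimes\C$ consists of subspaces stable under complex conjugation.
\end{lemm}
{\bf Proof.} Otherwise the $N_i$, and hence $W_1,\,W_2$ and the $\tau_i$, are defined over $\R$. The $4$-dimensional division algebra $D_p\otimes\R$ then acts on a real plane, which is impossible.
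\cqfd

\begin{prop}\label{quintuple}
Let $Y$ be as in Theorem \ref{dominating} and let $\ell\neq p$. The pair of $H^*(Y,\Qbar_\ell)$ has a quaternionic quintuple of distinguished subspaces, all of which are defined over $\Q_\ell$.
\end{prop}
{\bf Proof.} Let $X\subset Y$ be a smooth surface cut out by hyperplanes. By the weak Lefschetz theorem, $X$ and $Y$ have the same pair. The fibers of $(h_1,h_2):Y\rightarrow C_k\times C_k$ have dimension $\geq\dim Y-2$, so they all meet $X$. Hence $(h_1,h_2)$ is still surjective on $X$, and the $h_i^*$ define a $p$-web in $H^*(X,\Q_\ell)$ as in Lemma \ref{webexists}. In particular no $h_i$ is constant on $X$.

Let $f_i:X\rightarrow B_i$ be the pencil given by the Stein factorization of $h_{i\mid X}$. The curve $B_i$ dominates $C_k$, so its genus is $\geq2$. The subspaces $U_i$ are defined over $\Q_\ell$, and they are distinguished by Lemma \ref{distinguished}. By (W2) and Lemma \ref{threepencils}, the $N_i$ are exactly the graphs of the isomorphisms (\ref{deftau}). Thus $(U_i)$ is quaternionic.
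\cqfd

\subsection{Rational structures and fundamental groups}

\begin{prop}\label{norational}
Let $Y$ be as in Theorem \ref{dominating}, and let $(H,R)$ be a pair over $\Q$. Let $\Sigma$ be the set of primes $\ell\neq p$ such that $(H,R)\otimes\Q_\ell$ is not isomorphic to the pair of $H^*(Y,\Q_\ell)$.
\begin{enumerate}
\item The set $\Sigma$ contains a set of positive density.
\item If $(H,R)$ is the pair of $H^*(X,\Q)$, where $X$ is a connected compact K\"ahler manifold, then $\Sigma$ contains all the primes $\ell\neq p$.
\end{enumerate}
\end{prop}
{\bf Proof.} Let $\Qbar\subset\C$, and let $\mathcal Q$ be the finite set of quaternionic quintuples of distinguished subspaces of $H\otimes\Qbar$. The relations (\ref{quat}) have rational coefficients, so ${\rm Gal}(\Qbar/\Q)$ acts on $\mathcal Q$. It acts through ${\rm Gal}(L/\Q)$ for some finite Galois extension $L$. By Lemma \ref{noreal}, complex conjugation has no fixed point in $\mathcal Q$.

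Let $\ell\neq p$ be a prime outside $\Sigma$, and choose an embedding $\Qbar\rightarrow\Qbar_\ell$. The quintuple of Proposition \ref{quintuple} comes from an element of $\mathcal Q$. As it is defined over $\Q_\ell$, this element is fixed by a decomposition group at $\ell$. So if $\ell$ is unramified in $L$, its Frobenius class cannot be the class of complex conjugation. The first statement now follows from the Chebotarev density theorem.

For the second one, it suffices to show that $\mathcal Q$ is empty. We use the isotropic subspace theorem of Catanese \cite{catanese}: every plane $P\subset H^1(X,\C)$ on which the cup-product vanishes is contained in $f^*H^1(B,\C)$, for some holomorphic map $f$ from $X$ onto a curve $B$ of genus $\geq2$. The isotropic planes of $f^*H^1(B,\C)$ form a connected subset of $G(\C)$, which contains $P$ and is stable under conjugation. Hence every connected component of $G(\C)$ is stable under conjugation, and so is every distinguished subspace. We conclude by Lemma \ref{noreal}.
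\cqfd

\noindent{\bf Proof of Theorem \ref{dominating}.} The assertion on embeddings was obtained in sections \ref{secweb} to \ref{secpencils}. If $M\otimes\Q_\ell\cong H^*(Y,\Q_\ell)$ for one $\ell$, then $M$ is finite dimensional and graded commutative, and we apply Proposition \ref{norational} to its pair.

To deal with fundamental groups, we recall why the pair only depends on the pro-$\ell$ completion. Define the pair of a finitely generated pro-$\ell$ group $\Pi$ as that of the algebra $(\varprojlim H^*(\Pi,\Z/\ell^e))\otimes\Q$. Suppose that $\Pi=\Gamma^\ell$, with $\Gamma$ discrete or profinite. The map $H^j(\Pi,\Z/\ell^e)\rightarrow H^j(\Gamma,\Z/\ell^e)$ is bijective for $j=1$. It is injective for $j=2$, because an extension of $\Pi$ by $\Z/\ell^e$ is a pro-$\ell$ group, so that a splitting over $\Gamma$ extends to $\Pi$. The map $H^j(\pi_1(Y),\Z/\ell^e)\rightarrow H^j(Y,\Z/\ell^e)$ is also bijective for $j=1$ and injective for $j=2$. Hence the pair of $\pi_1(Y)^\ell$ is that of $H^*(Y,\Q_\ell)$.

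Let now $\Gamma$ be a finitely generated discrete group. Put $H:=H^1(\Gamma,\Q)$, and let $R\subset\bigwedge^2H$ be the annihilator of the image of $H_2(\Gamma,\Z)$ in $\bigwedge^2H_1(\Gamma,\Q)$. The group $\varprojlim H^2(\Gamma,\Z/\ell^e)=H^2(\Gamma,\Z_\ell)$ is an extension of ${\rm Hom}(H_2(\Gamma,\Z),\Z_\ell)$ by a finite group. So the pair of $\Gamma^\ell$ is $(H,R)\otimes\Q_\ell$, for every $\ell$. Furthermore, if $\Gamma=\pi_1(X)$ for a compact manifold $X$, then $H_2(X,\Z)\rightarrow H_2(\Gamma,\Z)$ is surjective, so $(H,R)$ is the pair of $H^*(X,\Q)$. The two assertions on $\pi_1(Y)^\ell$ thus follow from the two parts of Proposition \ref{norational}.
\cqfd

\begin{rema}\label{cofinal}{\rm
Let $Z$ be any projective variety of dimension $\geq2$ over $k$. The field $k(S)$ has transcendence degree $2$, so it embeds over $k$ in a finite extension of $k(Z)$. By de Jong's theorem \cite{dejong}, $Z$ has a smooth projective alteration $Y$ which dominates $S_k$. The conclusions of Theorem \ref{dominating} then hold for $Y$ and for every smooth projective variety dominating $Y$.}
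\end{rema}

\end{document}
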